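\documentclass[11pt,oneside]{amsart}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\DeclareMathOperator{\Card}{Card}

\begin{document}

\title[Existence of the Coulomb gap]{Existence of the Coulomb gap in the Efros--Shklovskii model with independent site energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let unit charges on a finite subset of $\mathbb Z^d$, at most one per site, repel each other through the Riesz kernel $|x-y|^{-s}$, $0<s<d$. They are placed in an external field which is the sum of an arbitrary deterministic term and of independent site energies with a common density $p$. It has been predicted since the 1970s that the single-particle density of states $\varrho(E)$ of the minimizing configuration vanishes at the Fermi level $E=0$. We prove this for every density $p$ with an integrable derivative, and show that a density of bounded variation is not enough. For the Coulomb interaction in dimensions two and three and smooth $p$, for instance Gaussian, we obtain $\varrho(E)=O(|E|^{\theta})$ for every $\theta<1/3$. The predicted exponent $d-1$ is not reached. The results hold for any strength of the disorder, any filling and any chemical potential, and the background charge need not be random. The proof rests on a rigidity property of the free energy as a concave function of fractional test charges, and on translations of the disorder by Riesz potentials of charges with vanishing moments.
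\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the {\it Coulomb glass}, also called the {\it Efros--Shklovskii model} \cite{ES,E}. It is the minimum energy problem for
\begin{equation}\label{ES}
\sum_{x\in\Lambda}(\varphi_x-\mu)n_x+\frac12\sum_{x,y\in\Lambda,\ x\ne y}\frac{(n_x-K)(n_y-K)}{|x-y|^{s}},\qquad n\in\{0,1\}^\Lambda .
\end{equation}
Here $\Lambda\subset\mathbb Z^d$ is finite, $0<s<d$, the constant $K$ is a neutralizing background charge, $\mu$ is the chemical potential, and the {\it site energies} $\varphi_x$ are independent with a common density $p$. The cases of physical interest are $s=1$, $d=2,3$. The {\it single-particle energy} at $x$ is
\[\varepsilon_x=\varphi_x-\mu+\sum_{y\ne x}\frac{n_y-K}{|x-y|^{s}},\]
evaluated at the minimizer $n$. The probability density of $\varepsilon_x$, averaged over $x$, is the {\it density of states} $\varrho_\Lambda$. Without interaction, $\varrho_\Lambda$ would be a translate of $p$. The repulsion is expected to force $\varrho_\Lambda(E)$ to vanish as $E\to0$ in the limit of large $\Lambda$. This effect is the {\it Coulomb gap}.

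The classical argument for the gap observes that an occupied site and an empty site, both with small $|\varepsilon_x|$, must lie far apart. That observation says nothing about two sites of the same kind, which could form dense clusters, and the argument is completed by neglecting such correlations (see Remarks~\ref{r-ES} and~\ref{r-later}). We know of no published proof that the gap exists in the model (\ref{ES}).

We prove that it exists whenever $p$ is absolutely continuous with $p'\in L^1$ (Theorem~\ref{th-gap}). For smooth $p$ we obtain a power rate, and show that dense clusters have superpolynomially small probability (Theorem~\ref{th-rate}). Pointwise estimates of $\varrho_\Lambda$ are derived in Corollary~\ref{cor-dos}. Theorem~\ref{th-sharp} shows that the gap can be absent if $p$ has a jump, and that no rate holds for all absolutely continuous $p$.

In particular, let $s=1$ and $d\in\{2,3\}$, and let the $\varphi_x$ be Gaussian of any positive variance. Then for every $\theta\in(0,1/3)$ there is a constant $C$, independent of $K$ and $\mu$, such that
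\begin{equation}\label{headline}\varrho_\Lambda(E)\leqslant C|E|^{\theta}\end{equation}
whenever $0<|E|\leqslant1/4$ and $\Lambda$ is a cube with at least $|E|^{-2}$ sites. We do not prove the predicted exponent $d-1$, and we do not treat uniformly distributed $\varphi_x$ with $0<K<1$ (see Remark~\ref{r-open}).

Our method is as follows. Suppose that $m$ empty sites have small single-particle energy. If fractional charges $t_1,\dots,t_m$ are put on them, the minimum energy of the remaining system is almost affine on the simplex $t_j\geqslant0$, $\sum t_j\leqslant1$. If each of these sites has another such site nearby, then the simplex cannot be displaced. More precisely, the same situation cannot recur after the field is changed by the potential of small signed charges on the $m$ sites, unless these charges are extremely small (Theorem~\ref{th-rigid}). Hence the set of fields which produce such a cluster has many disjoint translates. When the charges have vanishing moments, the translations change the law of the disorder only moderately, and so the cluster is improbable.

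Several ingredients are standard. Averaging over single site energies goes back to Wegner \cite{W}. Concavity in the disorder was combined with spatially spread perturbations of it by Aizenman and Wehr \cite{AW}. Translates of product measures were studied by Kakutani \cite{K} and Shepp \cite{Sh}, and Chatterjee \cite{C} developed a general method of deriving anticoncentration from small perturbations of the disorder.

\section{Preliminaries}\label{s-prel}

Fix $d\geqslant1$ and $s\in(0,d)$. Put $\kappa(x,y):=|x-y|^{-s}$ for $x\ne y$, and $\kappa(x,x):=0$. We write $B(x,R)$ for an open ball, and $|v|_1$, $|v|_2$, $|v|_\infty$ for the usual norms of a vector $v$. A {\it set of sites} is a finite set $\Lambda\subset\R^d$ whose points are at mutual distances at least $1$. A ball of radius $R\geqslant1$ thus contains at most $CR^d$ sites. The letter $C$ denotes constants which depend only on $d$, $s$, the density $p$ and an integer $m$ introduced later, unless otherwise stated.

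\subsection{Configurations and Gibbs measures}
A {\it configuration} on $\Lambda$ is an element $n\in\{0,1\}^\Lambda$, and a {\it field} is an element $f\in\R^\Lambda$. Define
\[U_x(n):=\sum_{y\in\Lambda}\kappa(x,y)n_y,\qquad H_f(n):=f\cdot n+\frac12\sum_{x\in\Lambda}U_x(n)n_x,\qquad\varepsilon^f_x(n):=f_x+U_x(n).\]
If $n_x=0$, then occupying $x$ changes $H_f$ by $\varepsilon_x^f(n)$. At a temperature $T>0$, the {\it free energy} and the {\it Gibbs measure} are
\[\Phi(f):=-T\log\sum_n e^{-H_f(n)/T},\qquad G_f(n):=e^{(\Phi(f)-H_f(n))/T}.\]
For $T=0$ we let $G_f$ be the limit of these measures, which is the uniform distribution on the minimizers of $H_f$.

Let $T>0$. By H\"older's inequality $\Phi$ is concave. For any $u\in\R^\Lambda$ and any set $\mathcal E$ of configurations,
\begin{equation}\label{tilt}
1\geqslant G_{f+u}(\mathcal E)=e^{(\Phi(f+u)-\Phi(f))/T}\sum_{n\in\mathcal E}e^{-u\cdot n/T}G_f(n).
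\end{equation}
Occupying an empty site $x$ is an injective operation which multiplies $G_f(n)$ by $e^{-\varepsilon_x^f(n)/T}$. Therefore
\begin{equation}\label{stab}
G_f\{n:\ n_x=0,\ \varepsilon^f_x(n)\leqslant c\}\leqslant e^{c/T}\quad\text{for all }c\in\R.
\end{equation}

\begin{lemma}\label{l-ph}
Put $f^*_x:=-f_x-\sum_{y\in\Lambda}\kappa(x,y)$. The map $n\mapsto1-n$ carries $G_f$ to $G_{f^*}$, and $\varepsilon^{f^*}_x(1-n)=-\varepsilon_x^f(n)$.
\end{lemma}

\begin{proof}
On expanding $H_{f^*}(1-n)-H_f(n)$, all terms containing $n$ cancel. The second assertion is immediate from the definitions.
\end{proof}

\subsection{Translates of product measures}
We consider two classes of probability densities $p$ on $\R$.
\begin{itemize}
\item[I.] {\it $p$ is absolutely continuous and $p'\in L^1(\R)$.}
\item[II.] {\it $p\in C^\infty(\R)$, and $\int_{\{p>0\}}|p^{(l)}|^2/p<\infty$ for every $l\geqslant1$.}
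\end{itemize}
In Case I, $p$ is bounded and uniformly continuous, and $p'=0$ a.e.\ on $\{p=0\}$. In Case II all derivatives vanish a.e.\ on $\{p=0\}$, so that $p^{(l)}=q_l\,p$ a.e.\ with $q_l\in L^2(p\,dx)$. Hence all $p^{(l)}$ are integrable, $\int q_l\,p=0$ for $l\geqslant1$, and $p$ is Lipschitz. In particular, Case II is contained in Case I. Both classes are invariant under reflection of $p$.

In the next two lemmas $\Lambda$ is any finite set, $b\in\R^\Lambda$, and $F(f):=\prod_{x\in\Lambda}p(f_x-b_x)$.

\begin{lemma}\label{l-hell}
In Case {\rm I} there is a nondecreasing function $\chi$, depending only on $p$, such that $\chi(0+)=0$ and
\[\int|F(f+u)-F(f)|\,df\leqslant2\bigl(|u|_1\,\chi(|u|_\infty)\bigr)^{1/2}\quad\text{for all }u\in\R^\Lambda.\]
\end{lemma}

\begin{proof}
Let $J(a):=\int\bigl(\sqrt{p(\xi+a)}-\sqrt{p(\xi)}\bigr)^2d\xi$. The integrand equals $|p(\xi+a)-p(\xi)|\,w_a(\xi)$, where
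\[w_a(\xi):=\frac{\bigl|\sqrt{p(\xi+a)}-\sqrt{p(\xi)}\bigr|}{\sqrt{p(\xi+a)}+\sqrt{p(\xi)}}\in[0,1]\qquad(0/0:=0).\]
As $a\to0$, we have $|p(\cdot+a)-p|/|a|\to|p'|$ in $L^1$, and $w_a\to0$ on $\{p>0\}$. Since $p'=0$ a.e.\ elsewhere, dominated convergence gives $J(a)=o(|a|)$. Put $\chi(a):=\sup_{0<|a'|\leqslant a}J(a')/|a'|$ for $a>0$, and $\chi(0):=0$. Then
\[\int\bigl(\sqrt{F(f+u)}-\sqrt{F(f)}\bigr)^2df=2-2\prod_x\Bigl(1-\frac{J(u_x)}2\Bigr)\leqslant\sum_xJ(u_x)\leqslant|u|_1\,\chi(|u|_\infty),\]
and the lemma follows by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{l-der}
In Case {\rm II}, for any $v_1,\dots,v_j\in\R^\Lambda$,
\[\int|\partial_{v_1}\cdots\partial_{v_j}F|\,df\leqslant C_j\prod_{i=1}^j|v_i|_2,\]
where $C_j$ depends only on $j$ and $p$.
\end{lemma}

\begin{proof}
Write $\varphi=f-b$. By the product rule, $\partial_{v_1}\cdots\partial_{v_j}F=F\sum_\pi X_\pi$ a.e., where $\pi=\{I_1,\dots,I_c\}$ runs through the partitions of $\{1,\dots,j\}$ and
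\[X_\pi:=\sum_{x_1,\dots,x_c\ \text{distinct}}\ \prod_{a=1}^c\Bigl(q_{\Card I_a}(\varphi_{x_a})\prod_{i\in I_a}v_i(x_a)\Bigr).\]
Under $F\,df$ the $\varphi_x$ are independent and the $q_l(\varphi_x)$ have mean zero. Thus terms with different sets $\{x_1,\dots,x_c\}$ are orthogonal in $L^2(F\,df)$. Each such set occurs $c!$ times, and so
\[\int X_\pi^2F\,df\leqslant c!\prod_{a=1}^c\Bigl(\|q_{\Card I_a}\|_{L^2(p\,dx)}^2\sum_x\prod_{i\in I_a}v_i(x)^2\Bigr).\]
The inner sum is at most $\prod_{i\in I_a}|v_i|_2^2$. It remains to apply the Cauchy--Schwarz inequality and to sum over $\pi$.
\end{proof}

\section{The Coulomb gap problem}\label{s-prob}

Let $\Lambda$ be a set of sites, let $b\in\R^\Lambda$, and let $f=b+\varphi$, where the $\varphi_x$ are independent with a bounded density $p$. Given $f$, choose $n$ according to $G_f$. The symbols $\PP$ and $\EE$ refer to the joint law of $(\varphi,n)$. Up to an additive constant, the energy (\ref{ES}) is $H_f$ with
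\begin{equation}\label{bES}b_x=-\mu-K\sum_{y\in\Lambda}\kappa(x,y).\end{equation}

For $\delta\in(0,1/2]$ and a ball $B$, put
\[N_\delta(B):=\Card\{x\in\Lambda\cap B:\ |\varepsilon_x^f(n)|\leqslant\delta\}.\]
We allow all temperatures in the range
\begin{equation}\label{T}0\leqslant T\leqslant\delta/\log(1/\delta),\end{equation}
and define
\[\mathcal N(\delta):=\sup\,R^{-d}\,\EE N_\delta\bigl(B(x_0,R)\bigr).\]
The supremum is taken over all $\Lambda$, $b$ and $x_0$, all $R\geqslant\delta^{-2/d}$, and all $T$ satisfying (\ref{T}). Lemma~\ref{l-weg} below, together with Lemma~\ref{l-ph}, gives $\mathcal N(\delta)=O(\delta)$, which is the order one would have without interaction.

\begin{problem}\label{prob}
Is $\mathcal N(\delta)=o(\delta)$ as $\delta\to0$?
\end{problem}

\begin{remark}\label{r-ES}
A depletion of the density of states near the Fermi level was proposed by Pollak \cite{P} and Srinivasan \cite{Sr}. Efros and Shklovskii \cite{ES} noted that a minimizer satisfies
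\[\varepsilon^f_y(n)-\varepsilon^f_x(n)\geqslant\kappa(x,y)\quad\text{whenever }n_x=1,\ n_y=0.\]
Hence an occupied and an empty site with energies in $[-\delta,\delta]$ are at least $(2\delta)^{-1/s}$ apart. If the two kinds of sites are well mixed, their number per unit volume is $O(\delta^{d/s})$. For $s=1$ this gives the prediction $\varrho(E)=O(|E|^{d-1})$. The assumption of weak correlations is made explicit, for instance, in \cite[Section~III.A]{MW}. It is not harmless, since simulations show that low-energy sites of the same kind do cluster \cite{DLR}.
\end{remark}

\begin{remark}\label{r-later}
The gap has been studied numerically \cite{BEGS,DLR,GP,Su} and by mean-field approximations \cite{MI,PD}; see \cite{Sk} for a recent survey. In dimension three, stability under many-particle moves is expected to make the gap deeper than any power \cite{E,ESS}. The results of these works are numerical or heuristic, and none of them is used below.
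\end{remark}

\section{Free energy and fractional test charges}\label{s-flat}

In this section and the next, $T>0$ satisfies (\ref{T}). We consider the set of {\it empty} sites of small energy,
\[S=S(f,n):=\{x\in\Lambda:\ n_x=0,\ |\varepsilon_x^f(n)|\leqslant\delta\}.\]

\subsection{Flat and pinned pairs}
Fix a set $Z\subset\Lambda$ with $m\geqslant1$ points, and put $\Lambda':=\Lambda\setminus Z$. We identify configurations on $\Lambda'$ with configurations on $\Lambda$ which vanish on $Z$. For $g\in\R^{\Lambda'}$, the symbols $\Phi(g)$, $G_g$ and $\varepsilon^g_x$ refer to the set of sites $\Lambda'$. For $t\in\R^Z$ and a configuration $n$ on $\Lambda'$, define
\[u^t_x:=\sum_{z\in Z}t_z\,\kappa(z,x)\quad(x\in\Lambda'),\qquad Y(n):=\bigl(U_z(n)\bigr)_{z\in Z}.\]
Thus $u^t$ is the potential of charges $t_z$ placed on $Z$, and $u^t\cdot n=t\cdot Y(n)$. Let $e_z$, $z\in Z$, be the coordinate vectors of $\R^Z$, and let $\Sigma$ be the convex hull of $0$ and the $e_z$.

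\begin{definition}\label{d-flat}
Let $h>0$. A pair $(g,y)\in\R^{\Lambda'}\times\R^Z$ is {\it $h$-flat} if
\begin{equation}\label{flat1}\Phi(g+u^{e_z})\geqslant\Phi(g)+y_z-h\quad\text{for all }z\in Z,\end{equation}
and there is a set $\mathcal E$ of configurations on $\Lambda'$ such that
\begin{equation}\label{flat2}G_g(\mathcal E)\geqslant e^{-h/T},\qquad|Y(n)-y|_\infty\leqslant h\quad\text{for all }n\in\mathcal E.\end{equation}
The pair is {\it $(h,r)$-pinned} if, moreover, $\mathcal E$ can be chosen so that for each $z\in Z$ there is $x_z\in\Lambda'$ with
\begin{equation}\label{pin}|x_z-z|\leqslant r,\qquad n_{x_z}=0\ \text{ and }\ \varepsilon^g_{x_z}(n)\leqslant h\quad\text{for all }n\in\mathcal E.\end{equation}
\end{definition}

There are finitely many choices of $\mathcal E$ and of the $x_z$, so both kinds of pairs form closed sets. Their projections to $\R^{\Lambda'}$ are therefore Borel.

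\begin{lemma}\label{l-soft}
Let $f\in\R^\Lambda$ and $h\geqslant\delta$, and put $g:=f|_{\Lambda'}$, $y:=-f|_Z$.
\begin{itemize}
\item[(i)] If $G_f\{Z\subset S\}\geqslant e^{-h/T}$, then $(g,y)$ is $h$-flat.
\item[(ii)] Let $x_z\in\Lambda'$ and $|x_z-z|\leqslant r$ for $z\in Z$. If $G_f\{z,x_z\in S\text{ for all }z\in Z\}\geqslant e^{-h/T}$, then $(g,y)$ is $(h,r)$-pinned.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the event in question. It is contained in $\{n|_Z=0\}$, and $G_g$ is $G_f$ conditioned on the latter event. Hence $G_g(\mathcal E)\geqslant e^{-h/T}$. If $n|_Z=0$, then $Y_z(n)-y_z=\varepsilon_z^f(n)$ for $z\in Z$, and $\varepsilon_x^g(n)=\varepsilon_x^f(n)$ for $x\in\Lambda'$. This gives (\ref{flat2}), and in case (ii) also (\ref{pin}). Finally,
\[\exp\frac{\Phi(g)+y_z-\Phi(g+u^{e_z})}T=\frac{G_f\{n|_Z=e_z\}}{G_f\{n|_Z=0\}}\leqslant e^{h/T},\]
which is (\ref{flat1}).
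\end{proof}

\begin{lemma}\label{l-affine}
Let $(g,y)$ be $h$-flat, and put $\psi(v):=\Phi(g+u^v)-\Phi(g)-v\cdot y$ for $v\in\R^Z$. Then
\begin{equation}\label{affine}-h\leqslant\psi(v)\leqslant2h\quad\text{for all }v\in\Sigma.\end{equation}
If $(g,y')$ is also $h$-flat, then $|y-y'|_\infty\leqslant3h$.
\end{lemma}

\begin{proof}
The function $\psi$ is concave, $\psi(0)=0$, and $\psi(e_z)\geqslant-h$ by (\ref{flat1}). This proves the lower bound. For any $v$ with $|v|_1\leqslant1$ we have $v\cdot Y(n)\leqslant v\cdot y+h$ on $\mathcal E$. Therefore (\ref{tilt}) and (\ref{flat2}) give
\begin{equation}\label{persist}1\geqslant G_{g+u^v}(\mathcal E)\geqslant e^{(\psi(v)-2h)/T}\qquad(|v|_1\leqslant1),\end{equation}
and the upper bound follows. Applying (\ref{affine}) at $v=e_z$ to both pairs, we obtain $|y_z-y_z'|\leqslant3h$.
\end{proof}

For a given $g$, the vectors $y$ for which $(g,y)$ is $h$-flat thus lie in a cube of side $3h$. Since $f|_Z$ is independent of $f|_{\Lambda'}$, it follows that
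\begin{equation}\label{window}
\PP\bigl\{(f|_{\Lambda'},-f|_Z)\text{ is $h$-flat}\ \big|\ f|_{\Lambda'}\bigr\}\leqslant\bigl(3h\|p\|_\infty\bigr)^m.
\end{equation}
We first deduce an estimate of Wegner type.

\begin{lemma}\label{l-weg}
$\PP\{Z\subset S\}\leqslant C\delta^m$.
\end{lemma}

\begin{proof}
By (\ref{T}), $\delta^m\geqslant e^{-m\delta/T}$. So for each $f$, either $G_f\{Z\subset S\}<\delta^m$, or Lemma~\ref{l-soft}(i) applies with $h=m\delta$. By (\ref{window}), the second alternative has probability at most $C\delta^m$.
\end{proof}

\subsection{Rigidity of pinned pairs}
Put $L:=1+(2m)^{1/s}$, and let
\[A(Z,h,r):=\{g\in\R^{\Lambda'}:\ (g,y)\text{ is $(h,r)$-pinned for some }y\}.\]
The following deterministic statement is the main step of the proof.

\begin{theorem}\label{th-rigid}
Let the points of $Z$ be at mutual distances at least $Lr$, and let $t\in\R^Z$ satisfy $|t|_1\leqslant1/2$. If both $g$ and $g+u^t$ belong to $A(Z,h,r)$, then
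\[|t|_\infty\leqslant24\,hr^s.\]
\end{theorem}

\begin{proof}
Let $(g,y)$ and $(g+u^t,y')$ be pinned. Let $\psi$ and $\psi'$ be the corresponding functions from Lemma~\ref{l-affine}, and let $x_z$ and $x_z'$ be the corresponding sites from (\ref{pin}). By the definitions,
\[\psi(t+v)=\psi(t)+v\cdot(y'-y)+\psi'(v)\quad\text{for all }v\in\R^Z.\]
Writing this for $v$ and for $2v$ and eliminating $y'-y$, we get
\[\psi(t)=2\psi(t+v)-\psi(t+2v)-2\psi'(v)+\psi'(2v).\]
Choose $v_z:=\max\{-t_z,0\}$. Since $|t|_1\leqslant1/2$, the four vectors $v$, $2v$, $t+v$ and $t+2v$ lie in $\Sigma$. Hence, by (\ref{affine}),
\[\psi(t)\geqslant-2h-2h-4h-h=-9h.\]

Let $\mathcal E$ be the set of configurations attached to $(g,y)$. By (\ref{persist}), $G_{g+u^t}(\mathcal E)\geqslant e^{-11h/T}$. On $\mathcal E$ the site $x_z$ is empty, and its single-particle energy in the field $g+u^t$ is at most $h+u^t_{x_z}$. Comparison with (\ref{stab}) gives $h+u^t_{x_z}\geqslant-11h$. We may also exchange the two pairs, which replaces $t$ by $-t$. Thus
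\begin{equation}\label{twosided}u^t_{x_z}\geqslant-12h\quad\text{and}\quad u^t_{x'_z}\leqslant12h\qquad\text{for all }z\in Z.\end{equation}

Choose $z$ with $|t_z|=|t|_\infty$, and let $x\in\Lambda'$, $|x-z|\leqslant r$. Then $\kappa(z,x)\geqslant r^{-s}$, whereas for every other $z'\in Z$,
\[\kappa(z',x)\leqslant(L-1)^{-s}r^{-s}=\frac{r^{-s}}{2m}.\]
Consequently $\operatorname{sign}(t_z)\,u^t_x\geqslant|t|_\infty r^{-s}/2$. Take $x=x_z$ if $t_z<0$, and $x=x_z'$ otherwise. The assertion now follows from (\ref{twosided}).
\end{proof}

\section{Relations between clusters and translates of the disorder}\label{s-clusters}

\subsection{Charges with vanishing moments}
Let $D$ be the dimension of the space of polynomials on $\R^d$ of degree at most $d-1$. Put
\[s_*:=\max\{s,d/2\},\qquad\sigma(R):=R^{s_*-s}(\log R)^{1/2}.\]
In this section $B$ is a ball of radius $R\geqslant3$, so that $\sigma(R)\geqslant1$, and $m>D$.

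\begin{lemma}\label{l-mom}
Let $Z\subset\Lambda\cap B$, and let $t\in\R^Z$ satisfy $\sum_zt_zP(z)=0$ for all polynomials $P$ of degree at most $d-1$. Then
\[|u^t|_\infty\leqslant|t|_1,\qquad|u^t|_1\leqslant CR^{d-s}|t|_1,\qquad|u^t|_2\leqslant C\sigma(R)|t|_1.\]
\end{lemma}

\begin{proof}
The first bound holds because $\kappa\leqslant1$ on $\Lambda\times\Lambda$. Let $B$ be centred at $0$. Summation over dyadic shells around $z\in Z$ gives
\[\sum_{x\in\Lambda,\ |x|<2R}\kappa(z,x)\leqslant CR^{d-s},\qquad\sum_{x\in\Lambda,\ |x|<2R}\kappa(z,x)^2\leqslant C\sigma(R)^2.\]
For $|x|\geqslant2R$, subtract from $z\mapsto|x-z|^{-s}$ its Taylor polynomial of degree $d-1$ at $0$. By the hypothesis on $t$, this yields $|u^t_x|\leqslant C|t|_1R^d|x|^{-s-d}$. These sites therefore contribute at most $CR^{d-s}|t|_1$ to $|u^t|_1$, and at most $CR^{d-2s}|t|_1^2$ to $|u^t|_2^2$.
\end{proof}

\begin{lemma}\label{l-small}
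Let $Z\subset\Lambda\cap B$ consist of $m$ points at mutual distances at least $Lr$. Put $A:=A(Z,h,r)$ and $k:=m-D$. In Case {\rm I}, for every $\tau\in(0,1/(2m)]$,
\begin{equation}\label{smallI}\PP\{f|_{\Lambda'}\in A\}\leqslant C(hr^s/\tau)^k+C\bigl(\tau R^{d-s}\chi(m\tau)\bigr)^{1/2}.\end{equation}
In Case {\rm II},
\begin{equation}\label{smallII}\PP\{f|_{\Lambda'}\in A\}\leqslant C\bigl(hr^s\sigma(R)\bigr)^k.\end{equation}
\end{lemma}

\begin{proof}
The vectors $t$ admitted in Lemma~\ref{l-mom} form a subspace of dimension at least $k$. Choose orthonormal vectors $t^1,\dots,t^k$ in it. For $\theta\in\R^k$ put $t(\theta):=\sum_i\theta_it^i$ and $u(\theta):=u^{t(\theta)}$. Then
\[|t(\theta)|_1\leqslant m|\theta|_\infty,\qquad|\theta|_\infty\leqslant\sqrt m\,|t(\theta)|_\infty.\]
Let $Q:=[0,\tau]^k$ with $\tau\leqslant1/(2m)$, and let $\omega:=24\sqrt m\,hr^s$. By Theorem~\ref{th-rigid}, for every $g$ the set $\{\theta\in Q:\ g-u(\theta)\in A\}$ has diameter at most $\omega$ in the norm $|\cdot|_\infty$. Its measure is therefore at most $\omega^k$. By Fubini's theorem and a change of variables,
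\begin{equation}\label{fubini}\int_A\int_QW\bigl(g+u(\theta)\bigr)\,d\theta\,dg\leqslant\omega^k\int W\,dg\end{equation}
for every measurable $W\geqslant0$ on $\R^{\Lambda'}$.

Let $F$ be the density of $f|_{\Lambda'}$. Taking $W=F$, we obtain
\[\int_AF\,dg\leqslant(\omega/\tau)^k+\sup_{\theta\in Q}\int\bigl|F(g+u(\theta))-F(g)\bigr|\,dg,\]
and (\ref{smallI}) follows from Lemmas~\ref{l-hell} and~\ref{l-mom}.

In Case II we use the inequality $|w(0)|\leqslant\tau^{-1}\int_0^\tau(|w|+\tau|w'|)$, valid for $w\in C^1[0,\tau]$. Applied in each of the variables $\theta_1,\dots,\theta_k$, it gives
\[F(g)\leqslant\tau^{-k}\sum_{I\subset\{1,\dots,k\}}\tau^{\Card I}\int_Q\bigl|F_I\bigl(g+u(\theta)\bigr)\bigr|\,d\theta,\]
where $F_I$ is the mixed derivative of $F$ in the directions $u^{t^i}$, $i\in I$. By Lemmas~\ref{l-der} and~\ref{l-mom}, $\int|F_I|\,dg\leqslant C\sigma(R)^{\Card I}$. Choose $\tau:=1/(2m\sigma(R))$, integrate over $A$, and apply (\ref{fubini}) with $W=|F_I|$. The result is $\int_AF\,dg\leqslant C(\omega/\tau)^k$, which is (\ref{smallII}).
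\end{proof}

\subsection{Separated pairs of sites}
An {\it $(m,r)$-pattern} consists of points $z_1,\dots,z_m$ at mutual distances at least $Lr$, and points $x_1,\dots,x_m$ with $0<|x_j-z_j|\leqslant r$. Since $L>1$, none of the $x_j$ belongs to $Z:=\{z_1,\dots,z_m\}$.

\begin{lemma}\label{l-comb}
Let $X\subset\R^d$ be finite, and let $X_r$ be the set of those $x\in X$ whose distance to $X\setminus\{x\}$ lies in $(r/2,r]$. If $\Card X_r\geqslant m(4L+1)^d$, then $X$ contains an $(m,r)$-pattern.
\end{lemma}

\begin{proof}
The points of $X_r$ are more than $r/2$ apart. By comparison of volumes, a ball of radius $Lr$ contains at most $(4L+1)^d$ of them. We can therefore choose $z_1,\dots,z_m\in X_r$ one after another at mutual distances at least $Lr$. Let $x_j$ be a nearest neighbour of $z_j$ in $X$.
\end{proof}

\begin{theorem}\label{th-pattern}
Let $3\leqslant R\leqslant\delta^{-2/d}$, and let $\Pi_r$ be the probability that $S\cap B$ contains an $(m,r)$-pattern. Then
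\[\Pi_r\leqslant C\delta^m+C(\delta R^d)^m\max_Z\,\PP\bigl\{f|_{\Lambda\setminus Z}\in A(Z,5m\delta,r)\bigr\},\]
where $Z$ runs through the sets admitted in Lemma~{\rm\ref{l-small}}.
\end{theorem}

\begin{proof}
There are at most $(CR^d)^{2m}\leqslant C\delta^{-4m}$ patterns in $\Lambda\cap B$. Fix $f$. If each pattern is contained in $S$ with $G_f$-probability less than $\delta^{5m}$, then $S\cap B$ contains a pattern with $G_f$-probability at most $C\delta^m$.

Otherwise some pattern is contained in $S$ with $G_f$-probability at least $\delta^{5m}$. By (\ref{T}), this is at least $e^{-h/T}$ with $h:=5m\delta$. By Lemma~\ref{l-soft}(ii), the pair $(f|_{\Lambda\setminus Z},-f|_Z)$ is then $(h,r)$-pinned for some $Z$. For a given $Z$, (\ref{window}) shows that this happens with probability at most
\[C\delta^m\,\PP\{f|_{\Lambda\setminus Z}\in A(Z,h,r)\}.\]
Summing over the at most $(CR^d)^m$ sets $Z$ completes the proof.
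\end{proof}

\section{Main results}\label{s-main}

\subsection{Statements of the main results}
We keep the notation of Section~\ref{s-prob}. The first theorem answers Problem~\ref{prob}.

\begin{theorem}\label{th-gap}
Let $0<s<d$. In Case {\rm I}, $\mathcal N(\delta)=o(\delta)$ as $\delta\to0$.
\end{theorem}

For smooth densities there is a power rate. Put
\[\gamma:=\frac{2d}{d+s_*}=\min\Bigl\{\frac43,\ \frac{2d}{d+s}\Bigr\}>1.\]

\begin{theorem}\label{th-rate}
Let $0<s<d$ and $1<\beta<\gamma$. In Case {\rm II},
\begin{equation}\label{rate}\mathcal N(\delta)=O(\delta^\beta)\quad\text{as }\delta\to0.\end{equation}
Moreover, for every $a>0$ there is $C=C(d,s,p,\beta,a)$ such that
\begin{equation}\label{cluster}\PP\bigl\{N_\delta\bigl(B(x_0,\delta^{-\beta/d})\bigr)>C\log(1/\delta)\bigr\}\leqslant C\delta^a\end{equation}
for all $\delta\in(0,1/2]$, all $\Lambda$, $b$ and $x_0$, and all $T$ satisfying {\rm(\ref{T})}.
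\end{theorem}

At zero temperature these bounds can be made pointwise. Let $\omega_p$ be the modulus of continuity of $p$.

\begin{corollary}\label{cor-dos}
Let Case {\rm I} hold, and let $T=0$, $\Lambda=\{1,\dots,\ell\}^d$ and $b\in\R^\Lambda$. Then the law of $\varepsilon^f_x(n)$, averaged over $x\in\Lambda$, has a density $\varrho_\Lambda$ such that
\begin{equation}\label{dos}\varrho_\Lambda(E)\leqslant C\,\frac{\mathcal N(2|E|)}{|E|}+\omega_p(|E|)\qquad\text{if }0<|E|\leqslant1/4\text{ and }\ell^d\geqslant|E|^{-2}.\end{equation}
The right-hand side tends to $0$ as $E\to0$. In Case {\rm II} it is $O(|E|^\theta)$ for every $\theta\in(0,\gamma-1)$.
\end{corollary}

Every vague limit of the measures $\varrho_\Lambda(E)\,dE$ as $\ell\to\infty$ therefore has a density obeying the bound in (\ref{dos}) for almost all $|E|\leqslant1/4$, after an adjustment of the constants.

The next theorem shows that bounded variation of $p$ is not sufficient in Theorem~\ref{th-gap}, and that the conclusion $o(\delta)$ cannot be improved within Case I.

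\begin{theorem}\label{th-sharp}
{\rm(i)} If $p$ is the uniform density on an interval, then $\liminf_{\delta\to0}\mathcal N(\delta)/\delta>0$.

{\rm(ii)} Let $\eta$ be a positive nondecreasing function on $(0,\infty)$ with $\eta(0+)=0$. Then there is a density $p$ in Case {\rm I} for which $\liminf_{\delta\to0}\mathcal N(\delta)/(\delta\eta(\delta))>0$.
\end{theorem}

\begin{remark}\label{r-open}
Two questions are left open here. First, $\gamma$ is smaller than the exponent $d/s$ of Remark~\ref{r-ES}, and we do not expect it to be optimal in Case II. Secondly, the examples proving Theorem~\ref{th-sharp} correspond to $K=0$ in (\ref{ES}). They do not decide whether there is a gap for uniformly distributed site energies when $0<K<1$.
\end{remark}

\subsection{An extension of the results}

\begin{theorem}\label{th-ext}
Theorems~{\rm\ref{th-gap}} and~{\rm\ref{th-rate}} remain valid if $(\Lambda,b)$ is random, provided that, conditionally on $(\Lambda,b)$, the $\varphi_x$ are independent with density $p$. Corollary~{\rm\ref{cor-dos}} remains valid for a random $b$ independent of $\varphi$.
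\end{theorem}

\begin{proof}
All the bounds are uniform in $\Lambda$ and $b$. Apply them conditionally and integrate.
\end{proof}

\section{Proofs of Theorems~\ref{th-gap} and~\ref{th-rate}}

We begin with three reductions. First, it is enough to obtain bounds which are uniform in $T>0$ satisfying (\ref{T}). Indeed, for fixed $\Lambda$, $b$ and $\delta$, the case $T=0$ then follows by dominated convergence.

Secondly, it is enough to bound $\Card(S\cap B)$ in place of $N_\delta(B)$. By Lemma~\ref{l-ph}, the occupied sites counted by $N_\delta(B)$ are the empty sites counted in a model of the same type, with $p$ reflected and with another $b$.

Thirdly, a ball of radius $R'\geqslant R$ is covered by $C(R'/R)^d$ balls of radius $R$. Hence
\begin{equation}\label{cover}\mathcal N(\delta)\leqslant CR^{-d}\sup_{\Lambda,b,x_0,T}\EE N_\delta\bigl(B(x_0,R)\bigr)\quad\text{whenever }R\leqslant\delta^{-2/d}.\end{equation}

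Below, $B$ is a ball of radius $R$, $X:=S\cap B$, and $r$ runs through the powers of $2$. If $\Card X\geqslant2$, then every point of $X$ lies in one of the sets $X_r$ of Lemma~\ref{l-comb} with $1\leqslant r<4R$.

\subsection{Proof of Theorem~\ref{th-gap}}
Take $m:=D+1$. Fix $M\geqslant2$, and define $R$ and $r_0$ by
\[R^d=M/\delta,\qquad r_0^d=1/(M\delta).\]
For small $\delta$ we have $3\leqslant R\leqslant\delta^{-2/d}$ and $r_0\geqslant1$. The constants $C$ below do not depend on $M$ or on the parameter $\lambda$.

We first show that
\begin{equation}\label{Pi0}\sup_{\Lambda,b,x_0,T}\ \max_{r<4R}\Pi_r\to0\quad\text{as }\delta\to0.\end{equation}
Fix $\lambda\geqslant1$, and put $\tau:=\lambda\delta R^s=\lambda M^{s/d}\delta^{1-s/d}$. Since $s<d$, we have $\tau\to0$. Also $\tau R^{d-s}=\lambda M$. Theorem~\ref{th-pattern} and (\ref{smallI}), with $k=1$, give for small $\delta$
\[\Pi_r\leqslant C\delta^m+CM^m\Bigl(\lambda^{-1}+\bigl(\lambda M\chi(m\tau)\bigr)^{1/2}\Bigr).\]
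Letting first $\delta\to0$ and then $\lambda\to\infty$, we obtain (\ref{Pi0}).

Let $X'$ be the set of points of $X$ which lie within distance $r_0$ of another point of $X$. Lemma~\ref{l-weg}, applied to sets of one and of two sites, gives
\[\EE\Card X'\leqslant CR^dr_0^d\delta^2=C,\qquad\EE(\Card X)^2\leqslant CM^2.\]
By Lemma~\ref{l-comb} and the Cauchy--Schwarz inequality,
\[\EE\Card X_r\leqslant m(4L+1)^d+CM\,\Pi_r^{1/2}.\]
Furthermore,
\[\Card X\leqslant1+\Card X'+\sum_{r_0<r<4R}\Card X_r,\]
and the sum has at most $C\log M$ terms. In view of (\ref{Pi0}), $\EE\Card X\leqslant C\log M$ for all sufficiently small $\delta$, uniformly in $\Lambda$, $b$, $x_0$ and $T$. Now (\ref{cover}) yields
\[\limsup_{\delta\to0}\frac{\mathcal N(\delta)}\delta\leqslant\frac{C\log M}M.\]
Since $M$ is arbitrary, the theorem follows.\qed

\subsection{Proof of Theorem~\ref{th-rate}}
It suffices to consider small $\delta$. Put $R:=\delta^{-\beta/d}$. Then $3\leqslant R\leqslant\delta^{-2/d}$, and
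\[\delta R^d\leqslant\delta^{-1},\qquad\delta^2R^{d+s_*}=\delta^{2-2\beta/\gamma}.\]
For $m>D$ and $r<4R$, Theorem~\ref{th-pattern} and (\ref{smallII}) give
\begin{align*}
\Pi_r&\leqslant C\delta^m+C(\delta R^d)^m\bigl(\delta R^{s_*}(\log R)^{1/2}\bigr)^{m-D}\\
&\leqslant C\delta^m+C\delta^{-D}\bigl(\delta^{2-2\beta/\gamma}(\log R)^{1/2}\bigr)^{m-D}.
\end{align*}
Since $\beta<\gamma$, we can fix $m$, depending only on $d$, $s$, $\beta$ and $a$, so that $\Pi_r\leqslant C\delta^{a+1}$.

There are at most $C\log(1/\delta)$ values of $r$ with $1\leqslant r<4R$. Thus, outside an event of probability at most $C\delta^a$, the set $X$ contains no $(m,r)$-pattern for any of them. By Lemma~\ref{l-comb} we then have $\Card X\leqslant C\log(1/\delta)$. This proves (\ref{cluster}).

We always have $N_\delta(B)\leqslant CR^d\leqslant C\delta^{-2}$. Hence (\ref{cluster}) with $a=2$ gives $\EE N_\delta(B)\leqslant C\log(1/\delta)$, and (\ref{cover}) gives $\mathcal N(\delta)\leqslant C\delta^\beta\log(1/\delta)$. Applying this with a slightly larger $\beta<\gamma$, we obtain (\ref{rate}).\qed

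\section{Proofs of Corollary~\ref{cor-dos} and Theorem~\ref{th-sharp}}

\subsection{Proof of Corollary~\ref{cor-dos}}
Almost surely, distinct configurations have distinct energies. In particular, the minimizer $n$ is unique and $\varepsilon^f_x(n)\ne0$ for all $x$.

Fix $x$. Let $n^0$ and $n^1$ minimize $H_f$ subject to $n_x=0$ and $n_x=1$, respectively, and put
\[V:=b_x+U_x(n^0),\qquad\Delta:=H_f(n^0)+\varphi_x+V-H_f(n^1).\]
Neither $V$ nor $\Delta$ depends on $\varphi_x$. Comparing $n^1$ with the configuration obtained from $n^0$ by occupying $x$, we see that $\Delta\geqslant0$. If $\varphi_x+V>\Delta$, then $n=n^0$ and $\varepsilon_x^f(n)=\varphi_x+V$. Otherwise, almost surely, $n=n^1$ and $\varepsilon_x^f(n)<0$. So on $(0,\infty)$ the law of $\varepsilon_x^f(n)$ has the density
\[\varrho_x(E)=\EE\bigl[p(E-V)\,1_{\{\Delta<E\}}\bigr].\]
The indicator is nondecreasing in $E$. Therefore $\varrho_x(E)\leqslant\varrho_x(E')+\omega_p(E)$ for $E\leqslant E'\leqslant2E$, and averaging over $E'$ gives
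\[\varrho_x(E)\leqslant E^{-1}\,\PP\{|\varepsilon_x^f(n)|\leqslant2E\}+\omega_p(E).\]
By Lemma~\ref{l-ph}, the same holds for $E<0$ with $|E|$ on the right.

The cube $\Lambda$ lies in a ball of radius $\sqrt d\,\ell\geqslant(2|E|)^{-2/d}$. Averaging over $x$ therefore gives (\ref{dos}). The last two assertions follow from Theorems~\ref{th-gap} and~\ref{th-rate}, because $p$ is uniformly continuous in Case I and Lipschitz in Case II.\qed

\subsection{Proof of Theorem~\ref{th-sharp}}
Suppose that $p$ vanishes on $(-\infty,0)$. Take $\Lambda=\mathbb Z^d\cap B(0,R)$, $b=0$ and $T=0$. The minimizer is almost surely $n=0$, and then $\varepsilon_x^f(n)=\varphi_x$. Letting $R\to\infty$, we get
\[\mathcal N(\delta)\geqslant c_d\int_0^\delta p(\xi)\,d\xi,\]
where $c_d$ is the volume of the unit ball. This proves (i), since a translation of $p$ can be absorbed in $b$.

For (ii), put $p(\xi):=\xi^{-1}\int_{2\xi}^{3\xi}\eta=\int_2^3\eta(\xi v)\,dv$ for $0<\xi\leqslant\xi_0$. This function is nondecreasing, locally Lipschitz, and tends to $0$ as $\xi\to0$. Hence it is absolutely continuous on $[0,\xi_0]$. If $\xi_0$ is small, it extends to a probability density in Case I which vanishes on $(-\infty,0]$. For $\delta\leqslant\xi_0$ we have $\int_0^\delta p\geqslant\frac\delta2\,p(\delta/2)\geqslant\frac\delta2\,\eta(\delta)$.\qed

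\section{Examples}

In both examples $s=1$ and $d\in\{2,3\}$, so that $\gamma=4/3$.

\begin{example}
Consider (\ref{ES}) with Gaussian site energies and arbitrary $K$ and $\mu$. The functions $p^{(l)}/p$ are polynomials, so Case II holds. Corollary~\ref{cor-dos}, with $b$ given by (\ref{bES}), yields (\ref{headline}). By (\ref{cluster}), for every $\beta\in(1,4/3)$ a ball of radius $\delta^{-\beta/d}$ contains $O(\log(1/\delta))$ sites with $|\varepsilon_x|\leqslant\delta$, except on an event of probability $O(\delta^a)$, with $a$ as large as we please. Without interaction, such a ball inside $\Lambda$ would typically contain a number of these sites of order $\delta^{1-\beta}$.
\end{example}

\begin{example}
Let the site energies in (\ref{ES}) be $\xi_x+\alpha\zeta_x$ with $\alpha>0$. Here $(\xi_x)$ is any random field, possibly correlated or discrete, and the $\zeta_x$ are identically distributed, independent of each other and of $(\xi_x)$. Let $\zeta_x$ have a density proportional to $\exp(-1/(1-\zeta^2))$ on $(-1,1)$. Each derivative of this density is the density times a rational function with poles at $\pm1$ only, so Case II holds. By Theorem~\ref{th-ext}, estimate (\ref{headline}) is valid with a constant depending only on $d$, $\alpha$ and $\theta$.

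Taking the $\xi_x$ independent and uniform, we see that the bound holds for the uniform distribution after an arbitrarily slight smoothing of its edges. If the edges are only replaced by linear slopes, then Case I holds, and the gap exists by Theorem~\ref{th-gap}.
\end{example}

\end{document}
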